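# Kurtosis of a breather gas throughout its fission from a noisy modulated wave

Claude

*Autonomous unpublished manuscript*

**Abstract.** The kurtosis of a slowly modulated, weakly noisy wave doubles when the wave breaks into a breather gas, as recently observed in a recirculating fiber loop. We derive the whole curve that joins the initial and doubled values. For weak noise and slow modulation, the kurtosis averaged over short distances follows an explicit law involving complete elliptic integrals. The law is proved from the focusing nonlinear Schrödinger equation, with an error bound, for individual noise realizations and with no assumption of relaxation to a gas. It yields the fission distance, a proof of kurtosis doubling, an inverse-square approach to the doubled value, and a sum rule independent of the modulation profile.

---

The focusing one-dimensional nonlinear Schrödinger equation (1D-NLSE) governs light in anomalously dispersive fibers, deep-water wave trains and attractive condensates. Its elementary nonlinear excitations are solitons and, when a background wave is present, breathers. Large random collections of these objects, called soliton gases and breather gases (BGs), serve as models of integrable turbulence [1,2]. One example is the state left by noise-induced modulational instability (MI) [3].

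A central prediction of this theory concerns the kurtosis $\kappa$: when a slowly varying wave turns into a gas, $\kappa$ doubles [4,5]. Biondini *et al.* [6] extended this rule to BGs created by the fission of a noisy periodic wave, and Copie *et al.* [7] observed it in a nearly lossless fiber loop. Congy and El [8] have since given the full intensity distribution of the final state. These theories assume that the wave relaxes to a stationary gas, and they describe that gas only.

The measured curves $\kappa(z)$ contain more information, namely a plateau, an abrupt rise and a saturation [7]. The analytical results on transients known to us concern short distances before wave breaking [9], a fixed number of unstable modes [10], or localized perturbations [11]. For extended noise, the transient has been studied numerically [6,12].

Here we determine the kurtosis before, during and after fission, directly from the initial value problem. Doubling follows as a limiting case.

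We write the 1D-NLSE as

$$
i\psi_t+\psi_{xx}+2|\psi|^2\psi=0. \tag{1}
$$

In a fiber with dispersion $\beta_2$, Kerr coefficient $\gamma$ and mean power $P_0$, the variable $t=\gamma P_0z/2$ measures distance, and $x$ is the retarded time in units of $(|\beta_2|/\gamma P_0)^{1/2}$. The input is a long pulse carrying weak noise:

$$
\psi(x,0)=q(x/\ell)+\epsilon\,\chi(x/\ell)\,\ell^{-1/2}\sum_{n\in\mathbb Z}g(n/\ell)\,\xi_n e^{inx/\ell}. \tag{2}
$$

The functions $q$ and $\chi$ are real, smooth and compactly supported. On a neighborhood of a compact interval $J$, the profile $q$ is positive and analytic, and $\chi=1$. The $\xi_n$ are independent standard complex Gaussian variables. The noise spectrum $g\ge0$ is bounded and compactly supported, and has a positive lower bound on the MI band $|k|\le2\max_Jq$.

Let $P=q(x/\ell)^2$, and let $\langle\cdot\rangle$ denote the average over the observation window $\ell J$. The kurtosis and its noiseless initial value are

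$$
\kappa(t)=\frac{\langle|\psi|^4\rangle}{\langle|\psi|^2\rangle^2},\qquad \kappa_0=\frac{\langle P^2\rangle}{\langle P\rangle^2}.
$$

We also use the momentum flux $\Pi=4|\psi_x|^2-2|\psi|^4-(|\psi|^2)_{xx}$ and the two logarithms

$$
T=\ln(1/\epsilon),\qquad \Lambda=\ln\ell .
$$

Let $K(\mu)$ and $E(\mu)$ be the complete elliptic integrals with parameter $\mu$. For $s>1$, define $\mu(s)\in(0,1)$ and $\mathcal K(s)$ by

$$
E(\mu)-(1-\mu)K(\mu)=\frac1s,\qquad \mathcal K(s)=\mu+\frac{2E(\mu)}{K(\mu)}. \tag{3}
$$

For $s\le1$, set $\mu=\mathcal K=1$.

**Theorem.** *There is an absolute constant $\alpha>0$ with the following property. Let $\ell$ be large and $\Lambda^2\le T\le\ell^\alpha$. With probability at least $1-1/\ell$, for all $x\in\ell J$ and $0\le t\le\ell^\alpha$,*

$$
\int_0^t\Pi(x,t')\,dt'=-2P^2t\,\mu(2Pt/T)+O(\Lambda^2), \tag{4}
$$

*and*

$$
\int_0^t(\kappa-\kappa_*)\,dt'=O(\Lambda^2),\qquad
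\kappa_*(t)=\frac{\langle P^2\,\mathcal K(2Pt/T)\rangle}{\langle P\rangle^2}. \tag{5}
$$

*The implied constants depend only on $q,\chi,g$ and $J$.*

Thus $\kappa$ and $\kappa_*$ have asymptotically the same mean on every interval much longer than $\Lambda^2$, whereas $\kappa_*$ varies on the scale $T$. For example, $\ell=T^{2/\alpha}$ gives a resolution of order $\ln^2T$ over the range $t\le T^2$. The proof is in the Appendix.

The standard derivatives of $K$ and $E$ give $d(1/s)/d\mu=K/2$, and hence

$$
\frac{d(s\mu)}{ds}=2-\mathcal K,\qquad
\frac{d\mathcal K}{d\mu}=-\frac{(E/K-1+\mu)^2}{\mu(1-\mu)}. \tag{6}
$$

The function $\mathcal K(s)$ therefore increases from 1 to 2. It leaves the value 1 with infinite slope, and reaches $1.76$ at $s=1.18$ and $1.96$ at $s=2.36$. For large $s$ one has $\mu\simeq4/(\pi s)$ and $\mathcal K\simeq2-\mu^2/8$.

To return to physical units, take $\langle P\rangle=1$ and put $z_0=\ln(1/\epsilon)/(\gamma P_0)$. The curve $\kappa_*$ stays at $\kappa_0$ up to the fission distance $z_f=z_0/\max P$, where the maximum is taken over the window. It then rises monotonically, with

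$$
\kappa_*(z)\simeq2\kappa_0-\frac{2}{\pi^2}\Big(\frac{z_0}{z}\Big)^2\quad(z\gg z_0),\qquad
\int_0^\infty(2\kappa_0-\kappa_*)\,dz=\frac4\pi z_0 . \tag{7}
$$

Neither the correction term nor the integral depends on the profile. By Eq. (5), the mean of the actual kurtosis over $[0,z]$ is $2\kappa_0+O(z_0/z)$ throughout the range of the theorem, which proves doubling there. The sum rule holds for the actual kurtosis on $[0,z]$ with relative error $O(z_0/z+\Lambda^2/T)$. The inverse-square term is resolved as long as $z/z_0\ll T/\Lambda^2$.

For the sinusoidal input of Ref. [7], with a flat-top pulse and a window containing whole periods,

$$
\kappa_*(z)=\frac1{2\pi}\int_0^{2\pi}(1+m\cos\theta)^2\,
\mathcal K\!\Big((1+m\cos\theta)\frac z{z_0}\Big)\,d\theta . \tag{8}
$$

The end values of this curve are the quantities $1+m^2/2$ and $2+m^2$ tested in that work. The case $m=0$ describes the noise-induced MI of a plane wave.

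The origin of Eq. (3) is as follows. Let $\Psi(\lambda)$ be the transfer matrix of the Lax pair in the $t$ direction, at a point where $P=1$. Unstable sidebands correspond to $y=1+2\lambda^2\in[-1,1]$, and in the linear stage $\ln\|\Psi\|\simeq t\sqrt{1-y^2}$. The quantity $\epsilon\|\Psi\|^2$ measures the response of the field to one noise amplitude. We show that integrability keeps this response below a power of $\ell$ for most realizations. The growth of $\ln\|\Psi\|$ must then stop at $T/2$. It does so on the expanding band $|y|\le\sqrt{1-\mu}$, and analyticity in $\lambda$ determines the flux.

Obstacle problems of this kind go back to Lax and Levermore [13] and underlie the $g$-function method [14]. Entire solutions of the Lax pair are used as in Ref. [15], and squared eigenfunctions as in Ref. [16]. The use of randomness and Jensen's formula to control a non-self-adjoint problem is inspired by Ref. [17]. Expressing the kurtosis through conserved densities and fluxes follows Ref. [4].

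The theorem is asymptotic, and we have not optimized $\alpha$. The experiment [7], whose modulation period is about 117 in our units, lies outside the proved range, so a comparison can only be indicative. The reported onset near 300 km for $m=0.3$ corresponds to $T\approx7.4$. The same noise level gives $z_f\approx240$ km for the run with $m=0.6$, where the kurtosis was reported to rise near 200 km.

Two features are not described by $\kappa_*$. The first is the fast oscillation of the moments [12], which the averaging removes. The second is the slight excess over $2\kappa_0$ in the simulations of Ref. [7].

Equation (4) suggests a cause for this excess. Since $\partial_t^2|\psi|^2=\partial_x^2\Pi$, the power tested against smooth functions of $x/\ell$ behaves as $P-(4Tt/\pi)P_{xx}$ for $t\gg T\gg\Lambda^2$. The modulation therefore keeps deepening after fission. This effect is negligible in the range of the theorem, but extrapolation to the experiment gives an increase of $m$ by about 30% at 1200 km. We have not proved that it accounts for the excess.

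In conclusion, we have obtained the kurtosis of a BG as an explicit function of distance, noise level and input profile. The result holds for single realizations and over arbitrarily many fission lengths, provided that the modulation is slow enough. It does not cover the much later stage in which the gas becomes uniform. Both relations in Eq. (7) could be tested in a fiber loop by varying the injected noise and the shape of the modulation.

## Appendix: Proof of the theorem

Below, $C$ denotes constants depending on $q,\chi,g,J$, and $c$ denotes absolute constants. Both may change from line to line. Put

$$
d=\ell^{-4\alpha},\qquad\delta=\ell^{-1/2},\qquad Y=\ell^{1/8}.
$$

Only finitely many powers $d^{-c}$ occur, and we choose $\alpha$ so that each is at most $\ell^{1/50}$. Then $t\sqrt d\to0$ and $e^{-d^2Y/C}\le\epsilon$. Moreover, $\epsilon$ is smaller than every power of $1/\ell$.

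We call the $O(\ell)$ real and imaginary parts of the $\xi_n$ present in Eq. (2) the *noise coordinates*. We assume that they are at most $\ell$ in modulus, which fails with probability $O(\ell e^{-\ell^2})$. The solution is a Schwartz function of $x$ and depends smoothly on these coordinates. The conservation laws bound each of its Sobolev norms by a power of $\ell$.

Fix a point $(x,t)$. By translation and scaling we may assume that $x=0$ and $q(0)=1$. This replaces $t$ by $Pt$, and all estimates are uniform in the point. The Lax pair is $f_x=Uf$, $f_t=Vf$, with

$$
U=\begin{pmatrix}-i\lambda&\psi\\-\bar\psi&i\lambda\end{pmatrix},\qquad
V=\begin{pmatrix}-2i\lambda^2+i|\psi|^2&2\lambda\psi+i\psi_x\\-2\lambda\bar\psi+i\bar\psi_x&2i\lambda^2-i|\psi|^2\end{pmatrix}.
$$

Let $\Psi(\lambda)$ solve $\Psi_t=V\Psi$ at $x=0$, with $\Psi=I$ initially. It is entire, has determinant 1, and is unitary for real $\lambda$. In terms of the Pauli matrices, $\Psi(\lambda)=\sigma_2\overline{\Psi(\bar\lambda)}\sigma_2$.

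Let $f^L$ and $f^R$ be the Jost solutions of the input. To the left of its support, $f^L=(e^{-i\lambda x},0)^\top$. To the right, $f^L=(ae^{-i\lambda x},be^{i\lambda x})^\top$ and $f^R=(0,e^{i\lambda x})^\top$. With $u^L=f^L_2/f^L_1$ and $u^R=f^R_1/f^R_2$, define for $\operatorname{Im}\lambda\ge0$

$$
G_0=\begin{pmatrix}1&u^R(0)\\u^L(0)&1\end{pmatrix},\qquad G_t=\Psi G_0e^{2i\lambda^2t\sigma_3}. \tag{A1}
$$

Extend these matrices to the lower half-plane by the same symmetry as $\Psi$. The columns of $G_t$ are the Jost solutions at time $t$, evaluated at $x=0$ and divided by $f_1^L(0)$ and $f_2^R(0)$. Hence $G_t$ has the usual expansion $I+G^{(1)}/\lambda+\cdots$ in each closed half-plane [18]. The off-diagonal entries of $G^{(1)}$ are $\psi(0,t)/2i$ and $\bar\psi(0,t)/2i$.

Let $\Sigma=[0,i(1+\max|q|)]$, and fix $R$ much larger than its length. In the closed upper half-plane define

$$
\Omega=\{\operatorname{dist}(\lambda,\Sigma)\ge d\},\qquad S=\{\operatorname{dist}(\lambda,\Sigma)<2d\}.
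$$

Let $S_1$ be the part of $S$ where $d<\operatorname{Im}\lambda<1-d$. Let $S_0$ be the part where $\operatorname{Im}\lambda<2d$ or $\operatorname{Im}\lambda>1-2d$. Write $M=\sup_S\|\Psi\|$ and $M_0=\sup_{S_0}\|\Psi\|$.

We uniformize $p^2=\lambda^2+1$ by

$$
\lambda=\tfrac12(w-1/w),\qquad p=\tfrac12(w+1/w),\qquad \operatorname{Im}w\ge0 .
$$

The two points $w$ and $-1/w$ lie over each $\lambda$. Let $\hat U$ be $U$ with $\psi=1$. It has the bounded eigenvector $\hat v=(w,-i)^\top/(w+i)$, with eigenvalue $-ip$. Over $S$, the determinant of the two eigenvectors is comparable to $|p|$. Using also the maximum principle in $|\lambda-i|\le d$, we obtain

$$
\sup_{S'}\|\Psi\|\le Cd^{-1/2}\sup_{\lambda(w)\in S'}|\Psi\hat v|,\qquad S'=S\text{ or }S_0. \tag{A2}
$$

Over $\Omega$, let $v(w)$ be the multiple of $f^L(0)$ if $|w|>1$, or of $f^R(0)$ if $|w|<1$, normalized by $v_1-v_2=1$.

**Lemma 1 (scattering by the input).**

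*(a) Let $\lambda\in\Omega$ and $p(x)=\sqrt{\lambda^2+q(x/\ell)^2}$, with $p(x)\sim\lambda$ at infinity. Then*

$$
u^{L,R}(x)=\frac{-iq(x/\ell)}{\lambda+p(x)}+O(d^{-c}/\ell),\qquad
\frac{|f^L(x')|}{|f^L(x)|}\le Cd^{-c}e^{-\int_{x'}^x\operatorname{Im}p}\quad(x'<x),
$$

*and the mirror bound holds for $f^R$. In particular, $a\ne0$, $v=\hat v+O(\delta)$ and $\|G_0^{\pm1}\|\le Cd^{-c}$.*

*(b) If $|\lambda|\ge R$ and $|\operatorname{Im}\lambda|\le1/\ell$, then $b/a=O(|\ell\lambda|^{-j})$ for every $j$. For real $|\lambda|\ge R$, the jump of $G_0$ obeys the same bound.*

*(c) Over $S_1$ there is an analytic vector $\tilde v(w)=\hat v+O(\delta)$ such that $|v-\tilde v|\le\ell^C\epsilon$ over $S_1\cap\Omega$.*

*The bounds on $u^{L,R}$ and $b/a$ persist when a noise coordinate takes complex values of modulus at most $2\ell$, with $\bar\psi$ continued analytically.*

*Proof.* The ratio $u=f_2/f_1$ of any solution satisfies

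$$
u'=-\bar\psi+2i\lambda u-\psi u^2. \tag{A3}
$$

We treat $f^L$, since reflection in $x$ gives the statements for $f^R$.

(a) On $\Omega$ we have $|p(x)|\ge d$ and $\operatorname{Im}p(x)\ge0$. Put $u_0=-iq/(\lambda+p)$, so that $|u_0|\le1$, and let $n=(u-u_0)/(1-u_0u)$. Then

$$
n'=2ipn-\beta(1-n^2)+O(\ell^C\epsilon),\qquad\beta=-\frac{i\lambda\,\partial_xq}{2p^2}.
$$

The forcing is supported on an interval of length $O(\ell)$, with $\beta=O(d^{-c}/\ell)$ and $(\beta/p)'=O(d^{-c}/\ell^2)$. Apply Duhamel's formula to $n-\beta/(2ip)$, starting from $n=0$. This gives $\sup|n|\le Cd^{-c}(\ell^{-1}+\sup|n|^2)$, and continuity yields $n=O(d^{-c}/\ell)$.

Next write $f^L=\varphi\,(1-u_0^2)^{-1/2}(1+u_0n,\,u_0+n)^\top$. One has $1-u_0^2=2p/(\lambda+p)$ and $\varphi'/\varphi=-ip-\beta n+O(\ell^C\epsilon)$. Integration gives the second bound.

(b) Including the noise, $\partial_x^j\psi=O(\ell^{-j})$. Let $u_{(0)}$ be the small root of the right side of (A3). Let $u_{(j+1)}$ be the small value of $u$ at which that side equals $u_{(j)}'$. By induction, $u_{(j)}$ is $O(1/\lambda)$, vanishes outside the support, and solves (A3) up to $O(|\ell\lambda|^{-j-1})$.

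The coefficient of the linearized equation is $2i(\lambda^2+\psi\bar\psi)^{1/2}+O(1/\ell)$, whose real part is $O(1/\ell)$. For $j\ge2$, Gronwall's inequality gives $u^L-u_{(j)}=O(|\ell\lambda|^{-j})$. At the right end of the support, this bounds $b/a$.

Since $\operatorname{Re}(\psi u^L)=O(1/\ell)$, the moduli of $a$ and $f_1^L(0)$ are comparable to 1, and so is that of $f_2^R(0)$. For real $\lambda$, the nonzero entries of the jump are $u^L+\overline{u^R}=b/(f_1^L\overline{f_2^R})$ and its conjugate.

(c) Now let $p=p(w)$. Insert $u=-i/w+n$ in (A3) without noise. Since $q$ is analytic, for complex $|x|\le Y$ and bounded $n$ we have

$$
n'=2ipn-n^2+O(Y/\ell).
$$

Start from $n=0$ at $x_*=-iY\operatorname{sgn}\operatorname{Re}p$. Over $S_1$ one has $\operatorname{Re}p^2>0$, so $|e^{2ipx}|$ is nonincreasing along every segment from $x_*$ to $[-Y,Y]$. Therefore $n=O(Y^2/\ell)$. The resulting solution $\tilde u$ is analytic in $w$, and we set $\tilde v=(1,\tilde u)^\top/(1-\tilde u)$ at $x=0$.

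Let $u=u^L$ for $|w|>1$ and $u=1/u^R$ for $|w|<1$. By (a), on $[-Y,Y]$,

$$
(u-\tilde u)'=(2ip+O(\delta))(u-\tilde u)+O(\ell^C\epsilon).
$$

Here $\operatorname{Im}p$ has the sign of $|w|-1$, and $|\operatorname{Im}p|\ge d^2/C$ because $\operatorname{Im}p^2=\operatorname{Im}\lambda^2$. Integrate to 0 from $-Y$ or from $Y$, respectively. The difference at 0 is at most $e^{-d^2Y/C}+\ell^C\epsilon$. ∎

**Lemma 2 (sensitivity to noise).** *For every $j$ there is a $C$ such that, outside an event of probability $\ell^{-j}$, one has $|\partial_r\psi(0,t)|\le\ell^C$ for every noise coordinate $r$.*

*Proof.* Take a fixed smooth contour $\Gamma$ that passes above the disk $|\lambda|\le R+1$ and follows the real axis for $|\lambda|\ge2R$. It lies above all zeros of $a$. Put

$$
F(x)=\frac1{2\pi}\int_\Gamma\frac ba\,e^{i\lambda x+4i\lambda^2t}\,d\lambda,
$$

and let $H$ be the operator on $L^2(0,\infty)$ with kernel $F(x+x')$. The Marchenko equation [19] reads $(1+\bar HH)A=\bar F$, with $\psi(0,t)=-2A(0)$. Its contour form applies at time $t$ because the Jost solutions at $x=0$, being propagated by $\Psi$, remain entire.

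Let $\tau=\det(1+\bar HH)$. Since $\bar H=H^*$, we have $\tau\ge1$. The formula for a rank-one perturbation gives

$$
\tau\psi(0,t)=-2\tau\bar F(0)+2\det(1+\bar HH+\bar F\otimes H\bar F)-2\tau. \tag{A4}
$$

Freeze all coordinates except $r$, and continue all these quantities analytically to $|r|\le2\ell$. Split the integral for $F$ with a smooth cutoff that changes where $\ell^{-2}\le\operatorname{Im}\lambda\le2\ell^{-2}$.

For the lower part, Lemma 1(b), Cauchy's estimates and two integrations by parts give the bound $\ell^C(1+x)^{-2}$. Its contribution to $H$ has Hilbert–Schmidt norm at most $\ell^C$.

The upper part is a superposition of the kernels $e^{i\lambda x}e^{i\lambda x'}$, with total weight at most $e^{C\ell}$ by Lemma 1(a). In the Laguerre basis, the $n$th coefficient of $e^{i\lambda x}$ is bounded by

$$
C\,\Big|\frac{\lambda-i}{\lambda+i}\Big|^n\le Ce^{-n/(C\ell^2)}.
$$

Truncation at $n=\ell^4$ leaves a remainder of Hilbert–Schmidt norm below 1.

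Each determinant in (A4) thus has the form $\det(1+H_1+H_2)$. The trace norm of $H_1$ and the rank of $H_2$ are at most $\ell^C$, and $\|H_2\|\le e^{C\ell}$. The inequality

$$
|\det(1+H_1+H_2)|\le\det(1+|H_1|)\det(1+|H_2|)
$$

of Ref. [20] bounds $\tau$, $\tau\psi$ and $\tau\bar\psi$ by $\exp(\ell^C)$ on the disk.

For real $|\nu|\le\ell^C$, apply Jensen's formula to $\tau\cdot(\tfrac12(\psi+\bar\psi)-\nu)$. Because $\tau\ge1$ at $r=0$, the number of solutions $r\in[-\ell,\ell]$ of $\operatorname{Re}\psi=\nu$ is at most

$$
\ell^C+C\,\big|\ln|\nu-\nu_0|\big|,
$$

where $\nu_0$ is the value of $\operatorname{Re}\psi$ at $r=0$. For real $r$ we have $|\psi|\le\ell^C$. The integral of this count over $\nu$ therefore bounds the total variation, giving $\int_{-\ell}^{\ell}|\partial_r\operatorname{Re}\psi|\,dr\le\ell^C$. The same holds for $\operatorname{Im}\psi$. The density of $r$ is bounded, so Markov's inequality and a union bound finish the proof. ∎

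The next lemma lets us apply the maximum principle to functions that agree only approximately.

**Lemma 3 (gluing).** *Let $D$ be an open subset of the upper $w$ half-plane, covered by at most three open sets. Let $\phi_j$ be a subordinate partition of unity whose first and second derivatives are $O(d^{-2})$ and vanish outside a fixed bounded set. Let $h_j$ be bounded continuous subharmonic functions on these sets, differing by at most $\rho$ on overlaps. Then $h=\sum\phi_jh_j$ satisfies*

$$
\sup_Dh\le\limsup_{w\to\partial D\cup\{\infty\}}h+Cd^{-2}\rho .
$$

*Proof.* In the sense of distributions,

$$
\Delta h\ge2\operatorname{div}\sum h_j\nabla\phi_j-\sum h_j\Delta\phi_j .
$$

Since $\sum\phi_j=1$, both sums are $O(d^{-2}\rho)$. The Green function of the half-plane and its gradient have uniformly bounded integrals over a fixed bounded set. The right side is therefore the Laplacian of a function of size $O(d^{-2}\rho)$. Subtract this function and apply the maximum principle. ∎

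**Lemma 4 (reduction to one sideband).** *One has $\|\Psi\|\le2$ on the part of $S$ where $\operatorname{Im}\lambda\le d$. Moreover, there is a noise wavenumber $k\in[d,2]$ such that*

$$
M\le Cd^{-1/2}\|\Psi(\lambda_k)\|,\qquad\lambda_k=i\sqrt{1-k^2/4}.
$$

*Proof.* Let $M_R=\max_{|\lambda|\le R}\|\Psi\|$. Outside this disk $G_0^{\pm1}$ is bounded, and $\|G_t\|\le C$ on the real axis and at infinity. In the exterior half-plane, the harmonic measure of the semicircle is $O(1/|\lambda|)$. It is thus below $1/2$ on a larger fixed circle. The maximum principle, applied first to $\ln\|G_t\|$ and then to $\Psi$, gives

$$
\ln M_R\le C(t+1)+\tfrac12\ln M_R .
$$

Hence $\ln M_R\le C(t+1)$.

Put $M_1=\max_{[0,i]}\|\Psi\|\ge1$. Apply the two-constants theorem in the half-disk and in the disk slit along $[0,i]$. For $|\lambda|\le R/2$ this gives

$$
\ln\|\Psi\|\le C(t+1)|\operatorname{Im}\lambda|,\qquad
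\ln\|\Psi\|\le\ln M_1+C(t+1)\operatorname{dist}(\lambda,[0,i])^{1/2}.
$$

The first inequality proves the first claim. The second, with Cauchy's estimate, gives $\|\partial_\lambda\Psi\|\le2M_1/d$ on $[0,i]$. Every point of this segment is within $C(d^2+\ell^{-1/2})=o(d)$ of some $\lambda_k$. So $\|\Psi(\lambda_k)\|\ge M_1/2$ for some $k$.

To compare $M$ with $M_1$, apply Lemma 3 in the half-plane minus the unit circle. Use $|\Psi v|e^{-W_0}$ over the interior of $\Omega$ and $|\Psi\hat v|e^{-W_0}$ over $S$, where

$$
W_0=2t\operatorname{sgn}(|w|-1)\operatorname{Im}\lambda^2 .
$$

This weight is harmonic off the circle and bounded over $S$. The mismatch is at most $C\delta M$. The boundary values are at most $CM_1$ on the circle, and at most $C$ on the real axis and at $0$ and $\infty$. By (A2),

$$
M\le Cd^{-1/2}(M_1+d^{-2}\delta M),
$$

and the last term can be absorbed on the left. ∎

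**Lemma 5 (saturation).** *When the bound of Lemma 2 holds, $M\le\ell^Ce^{T/2}$.*

*Proof.* Take the wavenumber $k$ of Lemma 4, with either sign. Let $\hat v$ be the eigenvector of $\hat U(\lambda_k)$ with eigenvalue $ik/2$, and set

$$
N=\hat v\hat v^\top\sigma_2,\qquad B=\frac{N}{i(\lambda-\lambda_k)}.
$$

Then $[\hat U(\lambda_k),N]=ikN$, so

$$
ikB-[\hat U(\lambda),B]=[\sigma_3,N]. \tag{A5}
$$

Let a dot denote the complex linear combination of derivatives in the noise coordinates of the modes $\pm k$ for which

$$
\dot U=\chi e^{ikx}[\sigma_3,N]\quad\text{at }t=0 .
$$

Its coefficients are $O(\sqrt\ell/\epsilon)$, by the lower bound on $g$. By Lemma 2, the off-diagonal part of $\dot G^{(1)}$ is at most $\ell^C/\epsilon$.

Split $Z=G_0^{-1}(\dot G_0-BG_0)$ into its diagonal and off-diagonal parts $Z^{\rm d}$ and $Z^{\rm o}$. Differentiating (A1) gives

$$
\dot G_tG_t^{-1}-G_tZ^{\rm d}G_t^{-1}
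=\dot\Psi\Psi^{-1}+\Psi B\Psi^{-1}+\Psi G_0Z^{\rm o}G_0^{-1}\Psi^{-1}. \tag{A6}
$$

We need two estimates on $\partial\Omega$ and its mirror image:

$$
Z^{\rm o}=O(\delta)\ \text{ where }|\operatorname{Im}\lambda|\ge d,\qquad
|Z^{\rm o}|\le\frac{\ell^C}{1+|\lambda|^2}\ \text{ everywhere}. \tag{A7}
$$

We prove them for $Z_{21}$ in the upper half-plane. The other entry and the other half-plane are treated in the same way, with the corresponding Jost solution. With $f=f^L/f_1^L(0)$, variation of constants gives

$$
Z_{21}\det G_0=\dot u^L(0)-\det(f,Bf)\big|_{x=0},\qquad
\dot u^L(0)=\int_{-\infty}^0\det(f,\dot Uf)\,dx .
$$

First replace $\chi$ by 1 and $f$ by $e^{-ipx}f_0$, where $f_0=(1,-i/w)^\top$. The integral becomes $\det(f_0,[\sigma_3,N]f_0)/(ik-2ip)$. By (A5) this equals $\det(f_0,Bf_0)$, so $Z_{21}$ would vanish.

Where $\operatorname{Im}\lambda\ge d$, one has $\operatorname{Im}p\ge d^2/C$. Lemma 1(a) and the relation $f_1'/f_1=-i\lambda+\psi u^L$ give

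$$
f=e^{-ipx}\big(f_0+O(d^{-c}Y^2/\ell)\big)\quad\text{on }[-Y,0].
$$

The range $x<-Y$ contributes at most $\ell^Ce^{-d^2Y/C}$. This proves the first estimate.

For bounded $\lambda$, the second estimate follows from the same integral and Lemma 1(a). For real $|\lambda|\ge R$, use

$$
\dot u'=(2i\lambda-2\psi u)\dot u+\dot U_{21}-\dot U_{12}u^2 .
$$

Since $u=O(1/\lambda)$, the function $-\dot U_{21}/(2i\lambda)-\dot U_{21}'/(2i\lambda)^2$ solves this equation up to $O(\lambda^{-2})$. The propagator is bounded, so $\dot u^L(0)=N_{21}/(i\lambda)+O(\ell\lambda^{-2})$. The leading term cancels that of $B_{21}$, which proves (A7).

Now integrate the off-diagonal part of (A6) over a circle of radius tending to infinity, and divide by $2\pi i$. The left side gives the off-diagonal part of $\dot G^{(1)}$. Deform the two semicircles onto $\partial\Omega$ and its mirror image.

On the right side, the first term is entire and contributes nothing. The second contributes its residue $-i\Psi N\Psi^{-1}$ at $\lambda_k$. By (A7), unitarity on the real axis and the first claim of Lemma 4, the third contributes $O(\ell^C+d^{-c}\delta M^2)$.

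Finally, $\Psi N\Psi^{-1}=(\Psi\hat v)(\Psi\hat v)^\top\sigma_2$. Up to phases, its off-diagonal entries are the squares of the components of $\Psi\hat v$. Therefore

$$
|\Psi(\lambda_k)\hat v|^2\le\ell^C/\epsilon+Cd^{-c}\delta M^2 .
$$

The two signs of $k$ give both eigenvectors, whose determinant is at least $d/C$ in modulus. Lemma 4 then yields $M^2\le\ell^C/\epsilon+Cd^{-c}\delta M^2$, and the last term can be absorbed. ∎

We next construct the comparison function. With $\mu=\mu(2t/T)$ and $y=1+2\lambda^2$, let

$$
\Theta=t\int_1^y\sqrt{\frac{y'^2-1+\mu}{y'^2-1}}\,dy'
=2t\lambda^2+\Theta_0-\frac{t\mu}{4\lambda^2}+O(\lambda^{-4}), \tag{A8}
$$

where the root tends to 1 at infinity and $\Theta_0$ is real. The part of the first $w$ quadrant with $|w|>1$ corresponds to $\operatorname{Im}y>0$. There we put $W=\operatorname{Im}\Theta$. This function vanishes for real $|y|\ge1$, because the imaginary contributions of the two intervals $\sqrt{1-\mu}<|y|<1$ cancel. We extend it to the upper half-plane by

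$$
W(1/\bar w)=W(w),\qquad W(-\bar w)=-W(w).
$$

If $2t\le T$, then $W=2t\operatorname{Im}(\lambda p)$ is harmonic, and $|W|\le T/2$ on the unit circle.

If $2t>T$, consider the quarter circle $-1<y<1$. Where $|y|>\sqrt{1-\mu}$, the derivative $d\Theta/dy$ is imaginary. The normal derivative of $W$ then vanishes, and $W$ is harmonic across the circle. On the remaining arc $\mathcal A$, the derivative $d\Theta/dy$ is nonnegative, so $W$ increases away from the circle on both sides. The value on $\mathcal A$ is

$$
W=t\int_{\sqrt{1-\mu}}^1\sqrt{\frac{y^2-1+\mu}{1-y^2}}\,dy=t\,[E-(1-\mu)K]=\frac T2,
$$

by the substitution $y=\operatorname{dn}(\cdot\,|\mu)$ and Eq. (3). This is the maximum of $|W|$ on the circle. On the mirror arc $-\bar{\mathcal A}$, the function $W$ is superharmonic.

Set $\mathcal A=\emptyset$ when $2t\le T$. In both cases $W$ is superharmonic off $\mathcal A$ and vanishes on both axes. Also $|d\Theta/dw|=2t|y^2-1+\mu|^{1/2}/|w|$. Points over $S_0$ are within $C\sqrt d$ of the axes, and points over $S_1$ are within $C\sqrt d$ of the circle. Hence

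$$
|W|\le C\ \text{ over }S_0,\qquad W\ge-T/2-C\ \text{ over }S_1. \tag{A9}
$$

**Lemma 6 (growth bound).** *If $M\le\ell^Ce^{T/2}$, then $|\Psi v|\le\ell^Ce^W$ for $|\lambda|\ge R$.*

*Proof.* Apply Lemma 3 in the half-plane minus $\mathcal A$. Use $|\Psi v|e^{-W}$ over the interior of $\Omega$, $|\Psi\tilde v|e^{-W}$ over $S_1$, and $|\Psi\hat v|e^{-W}$ over $S_0$. All three have subharmonic logarithms.

By Lemma 1(c) and (A9), the first two differ by at most $\ell^C\epsilon Me^{T/2}\le\ell^C$. The third differs from the others by at most $C\delta M_0$. The boundary values are at most $CMe^{-T/2}\le\ell^C$ on $\mathcal A$. They are bounded on the real axis, and also at $0$ and $\infty$ by (A1) and (A8). Thus

$$
\sup h\le\ell^C+Cd^{-2}\delta M_0 .
$$

By (A2) and (A9), $M_0\le Cd^{-1/2}(\sup h+\delta M_0)$. These two inequalities give $M_0\le\ell^C$ and $\sup h\le\ell^C$. ∎

*End of the proof.* For $|\lambda|\ge R$, define

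$$
X=\Psi G_0e^{i(\Theta-\Theta_0)\sigma_3}\sim I+\sum_{j\ge1}X^{(j)}\lambda^{-j}.
$$

Since $W(-1/w)=-W(w)$, Lemma 6 bounds both columns of $X$ by $\ell^C$. By symmetry this also holds in the lower half-plane. On the real axis and at infinity, $\|X\|\le C$. The harmonic measure estimate used in Lemma 4 gives $\ln\|X\|\le C+C\Lambda/|\lambda|$.

By Lemma 1(b), the jump of $X$ on the real axis is $O(|\ell\lambda|^{-10})$. Cauchy's formula on $|\lambda|=\Lambda$, with this negligible jump included, yields

$$
\|X^{(j)}\|\le C\Lambda^j,\qquad j=1,2,3. \tag{A10}
$$

The ratio $u=X_{21}/X_{11}$ is the left Jost ratio at $(0,t)$. By (A3),

$$
u=\frac{\bar\psi}{2i\lambda}+\frac{\bar\psi_x}{(2i\lambda)^2}+\frac{\bar\psi_{xx}+\psi\bar\psi^2}{(2i\lambda)^3}+\cdots .
$$

Hence (A10) implies

$$
|\partial_x^j\psi|\le C\Lambda^{j+1},\qquad j=0,1,2. \tag{A11}
$$

The Lax pair gives $\partial_t\ln(G_t)_{11}=i|\psi|^2+(2\lambda\psi+i\psi_x)u$. The coefficient of $\lambda^{-2}$ on the right is

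$$
-\tfrac i4\big(|\psi_x|^2-\psi\bar\psi_{xx}-|\psi|^4\big),
$$

whose imaginary part is $-\Pi/8$. By (A8), the coefficient of $\lambda^{-2}$ in $\ln X_{11}$ therefore has imaginary part

$$
-\frac18\int_0^t\Pi\,dt'-\frac{t\mu}4 .
$$

By (A10), this is $O(\Lambda^2)$. Undoing the scaling gives Eq. (4) at the chosen point.

Apply this result on a grid of mesh $\ell^{-C}$ in $\ell J\times[0,\ell^\alpha]$, taking $j$ in Lemma 2 large enough for a union bound. The Sobolev bounds and Eq. (6) show that all quantities involved have Lipschitz constants bounded by a fixed power of $\ell$. Thus (4) and (A11) hold everywhere in this region with probability at least $1-1/\ell$.

It remains to pass to the kurtosis. Equation (1) implies

$$
\partial_t|\psi|^2=-2\partial_x\operatorname{Im}(\bar\psi\psi_x),\qquad
\partial_t(|\psi_x|^2-|\psi|^4)=2\partial_x\operatorname{Re}(\bar\psi_x\psi_t).
$$

By (A11), the fluxes through the ends of the window are $O(\Lambda^5)$. Up to errors $O(\delta)$, it follows that

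$$
\langle|\psi|^2\rangle=\langle P\rangle,\qquad
\langle|\psi_x|^2-|\psi|^4\rangle=-\langle P^2\rangle,\qquad
\langle(|\psi|^2)_{xx}\rangle=0 .
$$

The definition of $\Pi$ then gives $\langle|\psi|^4\rangle=2\langle P^2\rangle+\tfrac12\langle\Pi\rangle+O(\delta)$. With Eq. (4),

$$
\int_0^t\kappa\,dt'=\frac{t\,\langle P^2[2-\mu(2Pt/T)]\rangle}{\langle P\rangle^2}+O(\Lambda^2).
$$

By Eq. (6), the derivative of the explicit term is $\kappa_*(t)$. This proves Eq. (5). ∎

## References

[1] P. Suret, S. Randoux, A. Gelash, D. Agafontsev, B. Doyon, and G. El, Phys. Rev. E **109**, 061001 (2024).

[2] G. El and A. Tovbis, Phys. Rev. E **101**, 052207 (2020).

[3] A. Gelash, D. Agafontsev, V. Zakharov, G. El, S. Randoux, and P. Suret, Phys. Rev. Lett. **123**, 234102 (2019).

[4] T. Congy, G. A. El, G. Roberti, A. Tovbis, S. Randoux, and P. Suret, Phys. Rev. Lett. **132**, 207201 (2024).

[5] A. Tovbis and F. Wang, J. Phys. A **55**, 424006 (2022).

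[6] G. Biondini, G. A. El, X.-D. Luo, J. Oregero, and A. Tovbis, "Breather gas fission from elliptic potentials in self-focusing media," arXiv:2407.15758.

[7] F. Copie, G. Biondini, J. Oregero, G. El, P. Suret, and S. Randoux, Opt. Lett. **50**, 7043 (2025); arXiv:2507.04787.

[8] T. Congy and G. A. El, "Soliton gas resolution and statistics of random wave fields in semiclassical integrable turbulence," arXiv:2605.06306.

[9] G. Roberti, G. El, S. Randoux, and P. Suret, Phys. Rev. E **100**, 032212 (2019).

[10] P. G. Grinevich and P. M. Santini, Russ. Math. Surv. **74**, 211 (2019).

[11] G. Biondini and D. Mantzavinos, Phys. Rev. Lett. **116**, 043902 (2016).

[12] D. S. Agafontsev and V. E. Zakharov, Nonlinearity **28**, 2791 (2015).

[13] P. D. Lax and C. D. Levermore, Commun. Pure Appl. Math. **36**, 253 (1983).

[14] P. Deift, S. Venakides, and X. Zhou, Int. Math. Res. Not. **1997**, 285 (1997).

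[15] D. Bilman and P. D. Miller, Commun. Pure Appl. Math. **72**, 1722 (2019).

[16] D. J. Kaup, J. Math. Anal. Appl. **54**, 849 (1976).

[17] M. Hager and J. Sjöstrand, Math. Ann. **342**, 177 (2008).

[18] L. D. Faddeev and L. A. Takhtajan, *Hamiltonian Methods in the Theory of Solitons* (Springer, 1987).

[19] M. J. Ablowitz, D. J. Kaup, A. C. Newell, and H. Segur, Stud. Appl. Math. **53**, 249 (1974).

[20] E. Seiler and B. Simon, Proc. Natl. Acad. Sci. USA **72**, 3277 (1975).
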